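\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem}
\newtheorem*{cora}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
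\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Hyperbolic volume and the homology of unit groups of continuous rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cG$ be the unit group of the rank ultraproduct of the algebras $\Mat_n(\C)$, that is, the universal linear sofic group. The symmetric powers of $\C^2$ define a homomorphism from $\SL_2(\C)$ to $\cG$. We prove that the hyperbolic volume class extends along it to a bounded class on $\cG$ with the same norm. Hence the unit group of a non-discrete irreducible continuous ring need be neither acyclic nor boundedly acyclic. In fact, the real homology and the bounded cohomology of $\cG$ are infinite-dimensional in every positive degree divisible by three, and $K_3$ of the ring maps onto $\R$. We also prove non-vanishing in degree three for certain metric ultraproducts of finite simple groups, and we show that the symmetric powers of any cocompact lattice in $\SL_2(\C)$ are dimension expanders.
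\end{abstract}

\section{Introduction}

Let $\omega$ be a non-principal ultrafilter on the positive integers. Disregarding matrices of small rank, we obtain from the algebras $\Mat_n(\C)$ the ring
\[
\cM=\prod_n \Mat_n(\C)\Big/\Big\{(a_n)\;\Big|\;\lim_\omega \tfrac1n\rank a_n=0\Big\}.
\]
It is a non-discrete irreducible continuous ring in the sense of J.~von Neumann, see \cite{vN,ElekSzabo}. Such rings are the algebraic counterparts of factors of type $\mathrm{II}_1$. Every unit of $\cM$ is represented by invertible matrices, so the unit group is
\[
\cG=\prod_n \GL_n(\C)\Big/\Big\{(g_n)\;\Big|\;\lim_\omega \tfrac1n\rank (g_n-1)=0\Big\}.
\]
This is the \emph{universal linear sofic group} of G.~Arzhantseva and L.~P\u aunescu \cite{AP}. If $\rank(g_n-1)$ is replaced by the projective rank $\min_{\lambda\ne0}\rank(g_n-\lambda)$, we get a quotient of $\cG$, which will be denoted by $\cP$. Homology and cohomology will always be those of the underlying discrete groups.

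P.~de la Harpe and D.~McDuff proved in \cite{dlHM} that the unit group of a properly infinite von Neumann algebra is acyclic, and that so is the general linear group of an infinite-dimensional vector space. Groups of this kind are also boundedly acyclic, which means that their real bounded cohomology vanishes in positive degrees, see \cite{FLM}. These arguments use infinitely many disjoint copies of the underlying space, so they do not apply in the presence of a finite rank function. We are concerned with the finite case.

\begin{question}
Is the unit group of every non-discrete irreducible continuous ring acyclic? Is it at least boundedly acyclic?
\end{question}

The known results on these groups are all vanishing theorems. J.~Bernard and F.\,M.~Schneider proved in \cite{BS} that every unit is a product of seven commutators. Thus $\HH_1$ is trivial and every quasimorphism is bounded. The unit group has the Bergman property \cite{Schneider}, and it has no non-trivial unitary representation on a separable Hilbert space \cite{ST}. Moreover, A.~Thom and J.~Wang proved in \cite{ThomWang} that every element of the ring is an additive commutator, so there is no trace from which to build characteristic classes.

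Nevertheless, both parts of the question have a negative answer. Let $\pi_n\colon\SL_2(\C)\to\SL_n(\C)$ be the $(n-1)$-th symmetric power. The sequence $(\pi_n)$ defines a homomorphism
\[
\pi\colon \SL_2(\C)\to\cG .
\]
Let $\vol\in\HH^3_b(\SL_2(\C);\R)$ be the class given by the volume of ideal tetrahedra in hyperbolic space, and let $v_3$ be the volume of the regular one. Our main result is the following.

\begin{thma}
There is a class $\beta\in\HH^3_b(\cG;\R)$ with $\pi^*\beta=\vol$ and $\|\beta\|_\infty=v_3$. If $M$ is a closed, oriented, hyperbolic $3$-manifold and $\rho\colon\pi_1M\to\SL_2(\C)$ is a lift of its holonomy, then the class $(\pi\rho)_*[M]\in\HH_3(\cG;\R)$ has $\ell^1$-seminorm $\Vol(M)/v_3$.
\end{thma}

\begin{cora}
The unit group of $\cM$ is neither acyclic nor boundedly acyclic.
\end{cora}

\begin{rem}
We have not found the question in print in this form, nor any earlier non-vanishing result for $\cG$. Our method says nothing about von Neumann's original example, the completion of $\varinjlim \Mat_{2^n}(\C)$, or about ultraproducts over a fixed finite field.
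\end{rem}

The closest earlier work concerns a fixed dimension $n$. A.\,B.~Goncharov defined in \cite{Goncharov} a cocycle $B_n$ on generic quadruples of complete flags in $\C^n$. M.~Bucher, M.~Burger and A.~Iozzi extended it in \cite{BBI} to all quadruples. They proved that $|B_n|\le c_nv_3$, where
\[
c_n=\frac{n^3-n}{6},
\]
and that $B_n$ pulls back under $\pi_n$ to $c_n$ times the volume. Our class is the limit of $B_n/c_n$.

The difficulty is to show that this limit is defined on $\cG$. The function $B_n$ is generically a sum of $c_n$ volumes of ideal tetrahedra, and a perturbation of rank one may change every one of them. We will prove that, in spite of this, the sum changes by $O(n^2)$. The reason is that the number of non-zero terms in $B_n(F_0,F_1,F_2,F_3)$ is at most $n$ times the Bruhat distance from $F_2$ to $F_3$. This estimate is established in Section~\ref{sec:flags}, and the class $\beta$ is constructed in Section~\ref{sec:class}.

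A block which occupies a proportion $t$ of the dimension contributes to $\beta$ with weight $t^3$. Combining this with Galois conjugation, we will prove the next result in Section~\ref{sec:higher}.

\begin{thma}
For all $j\ge1$, the spaces $\HH_{3j}(\cG;\R)$ and $\HH^{3j}_b(\cG;\R)$ are infinite-dimensional. Moreover, there is a surjective homomorphism $K_3(\cM)\to\R$.
\end{thma}

Metric ultraproducts of finite simple groups were studied by A.~Thom and J.\,S.~Wilson in \cite{ThomWilson}. A finite group has no real homology and no bounded cohomology in positive degrees. Section~\ref{sec:finite} shows that these properties can be lost in the limit.

\begin{thma}
If the characteristics of the finite fields $\F_{q_n}$ grow fast enough, then $\HH_3(\,\cdot\,;\R)$ and $\HH^3_b(\,\cdot\,;\R)$ are non-zero for the metric ultraproduct of the groups $\PSL_n(\F_{q_n})$.
\end{thma}

Finally, the estimate has a consequence which does not involve ultraproducts. A.~Wigderson proposed irreducible representations as a source of dimension expanders. A.~Lubotzky and E.~Zelmanov carried this out in \cite{LZ} for unitary representations with a spectral gap; see \cite{BY} for another construction, valid over all fields. In Section~\ref{sec:exp} we will use the volume in place of the spectral gap, for representations which are not unitary.

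\begin{thma}
Let $S$ be a finite generating set of a cocompact lattice in $\SL_2(\C)$. There is $\varepsilon>0$ such that, for all $n$ and all subspaces $W\subset\C^n$ with $\dim W\le n/2$,
\[
\max_{s\in S}\,\dim\big(W+\pi_n(s)W\big)\ge(1+\varepsilon)\dim W.
\]
\end{thma}

\section{Flags and the Borel cocycle}\label{sec:flags}

Here the dimension $n$ is fixed. By a \emph{flag} we mean a complete flag $F=(F^0\subset\dots\subset F^n)$ in $\C^n$, with $\dim F^j=j$. We measure the distance between flags as follows.

\begin{definition}
For subspaces $W,W'$ of the same dimension, and for flags $F,F'$, put
\[
d(W,W')=\dim W-\dim(W\cap W'),\qquad d(F,F')=\max_j d(F^j,F'^j).
\]
\end{definition}

Both functions are $\GL_n(\C)$-invariant metrics. Let $g,h\in\GL_n(\C)$ and $\lambda\in\C^*$. The space $g\big(F^j\cap\ker(g-\lambda h)\big)$ lies in $gF^j\cap hF^j$, and therefore
\begin{equation}\label{eq:rank}
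d(gF,hF)\le\rank(g-\lambda h).
\end{equation}
Everything in this paper rests on the following estimate.

\begin{proposition}\label{prop:lip}
For any flags $F_0,\dots,F_3$ and $F_0',\dots,F_3'$ in $\C^n$,
\[
\big|B_n(F_0,\dots,F_3)-B_n(F'_0,\dots,F'_3)\big|\le 6v_3n^2\sum_{i=0}^3d(F_i,F_i').
\]
\end{proposition}

We first recall the definition of $B_n$ and derive two formal properties. The proposition is proved in the second subsection.

\subsection{The cocycle}

Let $x_0,\dots,x_3$ be vectors in a complex vector space. If they are all non-zero and span a plane, they define four points on a projective line. In that case $\Vol(x_0,\dots,x_3)$ denotes the signed volume of the ideal tetrahedron with these vertices. In all other cases we set $\Vol(x_0,\dots,x_3)=0$. Thus $|\Vol|\le v_3$, and $\Vol$ vanishes unless the four vectors are coplanar and pairwise independent.

Given flags $F_0,\dots,F_3$, choose vectors $x_i^j\in F_i^j\setminus F_i^{j-1}$. For $J=(j_0,\dots,j_3)$ in $\{0,\dots,n-1\}^4$, put
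\[
S_J=F_0^{j_0}+\dots+F_3^{j_3},\qquad V_J=\Vol\big(x_0^{j_0+1},\dots,x_3^{j_3+1}\big),
\]
where the four vectors are taken in $\C^n/S_J$. The number $V_J$ depends only on the flags. We define
\[
B_n(F_0,\dots,F_3)=\sum_JV_J .
\]

We identify $\C^n$ with the space of binary forms of degree $n-1$, using the monomial basis. For the line $\xi\in\mathbf P^1(\C)$ spanned by a linear form $\ell$, let $\varphi_n(\xi)$ be the flag whose $j$-th member consists of the multiples of $\ell^{\,n-j}$. Then $\varphi_n(g\xi)=\pi_n(g)\varphi_n(\xi)$.

\begin{theorem}[Bucher, Burger and Iozzi, \cite{BBI}]\label{thm:BBI}
The function $B_n$ is Borel measurable, alternating and $\GL_n(\C)$-invariant. It has the following properties, with no assumption of general position:
\begin{enumerate}
\item $\sum_{i=0}^4(-1)^iB_n(F_0,\dots,\widehat{F_i},\dots,F_4)=0$.
\item $|B_n(F_0,\dots,F_3)|\le c_nv_3$.
\item $B_n(\varphi_n(\xi_0),\dots,\varphi_n(\xi_3))=c_n\Vol(\xi_0,\dots,\xi_3)$.
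\end{enumerate}
\end{theorem}

We write $\delta$ for the homogeneous coboundary, so that the first property reads $\delta B_n=0$.

\begin{lemma}\label{lem:prism}
Let $p$ and $q$ be maps from a set $X$ to the set of flags, and put
\[
h(y_0,y_1,y_2)=\sum_{i=0}^2(-1)^iB_n\big(p(y_0),\dots,p(y_i),q(y_i),\dots,q(y_2)\big).
\]
Then $\delta h=q^*B_n-p^*B_n$.
\end{lemma}
\begin{proof}
We have $h=B_n\circ P$, where $P$ is the usual prism operator. It satisfies $\partial P+P\partial=q_*-p_*$, and $B_n\circ\partial=0$.
\end{proof}

\begin{lemma}\label{lem:add}
Suppose that a subspace $W$ of dimension $m$ is a member of each of the flags $F_0,\dots,F_3$. Let $F_i'$ and $F_i''$ be the induced flags in $W$ and in $\C^n/W$. Then
\[
B_n(F_0,\dots,F_3)=B_m(F_0',\dots,F_3')+B_{n-m}(F_0'',\dots,F_3'').
\]
\end{lemma}
\begin{proof}
If $j_i\ge m$ and $j_l<m$ for some $i$ and $l$, then $x_l^{j_l+1}\in W\subset S_J$, so $V_J=0$. The terms with all $j_i<m$ give the first summand, and those with all $j_i\ge m$ give the second.
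\end{proof}

\subsection{Proof of the estimate}

We start by bounding $B_n$ when two of its arguments are close to each other.

\begin{lemma}\label{lem:thin}
For any four flags, $|B_n(F_0,F_1,F_2,F_3)|\le 2v_3n^2\,d(F_2,F_3)$.
\end{lemma}
\begin{proof}
Put $r=d(F_2,F_3)$. It suffices to show that $V_J\ne0$ for at most $2n^2r$ indices $J$.

We first count the possible pairs $(j_2,j_3)$. By the Bruhat decomposition, there are a basis $e_1,\dots,e_n$ and a permutation $w$ such that
\[
F_2^j=\langle e_c\mid c\le j\rangle,\qquad F_3^j=\langle e_c\mid w(c)\le j\rangle .
\]
For every $j$ we then have
\begin{equation}\label{eq:cross}
\#\{c\le j\mid w(c)>j\}=\#\{c>j\mid w(c)\le j\}=d(F_2^j,F_3^j)\le r.
\end{equation}
Write $j_2=a-1$ and $j_3=w(b)-1$, so that we may take $x_2^{j_2+1}=e_a$ and $x_3^{j_3+1}=e_b$. If $V_J\ne0$, then $e_a$ and $e_b$ are independent modulo $S_J$, and hence modulo
\[
F_2^{j_2}+F_3^{j_3}=\langle e_c\mid c<a\text{ or }w(c)<w(b)\rangle .
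\]
This forces $a<b$ and $w(a)>w(b)$. In other words, $(a,b)$ is an inversion of $w$.

The number of inversions is bounded as in the inequality of Diaconis and Graham \cite{DG}. If $w(a)\ge b$, then $a$ belongs to the first set in \eqref{eq:cross} for $j=b-1$. This leaves at most $r$ choices of $a$ for each $b$. If $w(a)<b$, then $b$ belongs to the second set for $j=w(a)$. This leaves at most $r$ choices of $b$ for each $a$. So at most $2nr$ pairs $(j_2,j_3)$ can occur.

There are $n$ values of $j_1$. It remains to see that, once $j_1,j_2,j_3$ are fixed, at most one $j_0$ gives $V_J\neq0$. Let $u(j)$ be the dimension of the span of $x_1^{j_1+1},x_2^{j_2+1},x_3^{j_3+1}$ modulo
\[
F_0^j+F_1^{j_1}+F_2^{j_2}+F_3^{j_3}.
\]
If $V_J\ne0$, these three vectors span a plane in $\C^n/S_J$, and $x_0^{j_0+1}$ is a non-zero vector of that plane. Hence $u(j_0)=2$ and $u(j_0+1)=1$. Since $u$ is non-increasing, this determines $j_0$.
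\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
We change one flag at a time. Since $B_n$ is alternating, we may assume that only $F_3$ changes. Apply the cocycle identity to $(F_0,F_1,F_2,F_3,F_3')$. It expresses
\[
B_n(F_0,F_1,F_2,F_3)-B_n(F_0,F_1,F_2,F_3')
\]
as a signed sum of three terms $B_n(F_i,F_l,F_3,F_3')$. Each of them is bounded by Lemma~\ref{lem:thin}.
\end{proof}

\section{The volume class}\label{sec:class}

We now let $n$ tend to infinity. We will work with the projective group $\cP$, and we keep the letter $\pi$ for the induced homomorphism from $\SL_2(\C)$ to $\cP$. The first theorem of the introduction follows from the next one by pulling $\beta$ back to $\cG$.

\begin{theorem}\label{thm:main}
There is a class $\beta\in\HH^3_b(\cP;\R)$ with the following properties:
\begin{enumerate}
\item $\pi^*\beta=\vol$.
\item Both $\beta$ and its pull-back to $\cG$ have norm $v_3$.
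\item Let $M$ be a closed, oriented, hyperbolic $3$-manifold, and $\rho$ a lift of its holonomy. Then $\|(\pi\rho)_*[M]\|_1=\Vol(M)/v_3$, both in $\HH_3(\cG;\R)$ and in $\HH_3(\cP;\R)$.
\end{enumerate}
\end{theorem}

\subsection{Bounded cohomology}

We collect the standard facts that we need, see \cite{Gromov,Frigerio}. The bounded cohomology $\HH^*_b(G;\R)$ of a group $G$ is computed by the bounded invariant functions on the powers of $G$, with the differential $\delta$. It carries the seminorm $\|\cdot\|_\infty$. Real homology carries the seminorm $\|\cdot\|_1$. Maps induced by homomorphisms do not increase either seminorm, and
\begin{equation}\label{eq:dual}
|\langle\alpha,z\rangle|\le\|\alpha\|_\infty\|z\|_1 .
\end{equation}
Conversely, if $\|z\|_1>0$, then some bounded class does not vanish on $z$.

The class $\vol$ is represented by $(g_0,\dots,g_3)\mapsto\Vol(g_0\xi,\dots,g_3\xi)$, for any point $\xi\in\mathbf P^1(\C)$. It changes sign under complex conjugation. The holonomy of a closed, oriented, hyperbolic $3$-manifold $M$ has a lift $\rho$ to $\SL_2(\C)$, see \cite{Culler}. Regarding $[M]$ as a class in $\HH_3(\pi_1M;\R)$, we have
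\begin{equation}\label{eq:GT}
\langle\rho^*\vol,[M]\rangle=\Vol(M)=v_3\,\|[M]\|_1 .
\end{equation}
The second equality is the theorem of Gromov and Thurston \cite{Thurston}.

\subsection{Construction of the class}

Fix a sequence $E=(E_n)$, where $E_n$ is a flag in $\C^n$. For elements $g_i\in\cP$ represented by sequences $(g_{i,n})$, put
\[
b_E(g_0,\dots,g_3)=\lim_\omega\frac1{c_n}B_n(g_{0,n}E_n,\dots,g_{3,n}E_n).
\]

\begin{lemma}\label{lem:def}
The function $b_E$ is a well-defined invariant cocycle on $\cP$, bounded by $v_3$. Its class in $\HH_b^3(\cP;\R)$ does not depend on $E$.
\end{lemma}
\begin{proof}
Let $(g'_{i,n})$ be other representatives. By \eqref{eq:rank}, the numbers $d(g_{i,n}E_n,g'_{i,n}E_n)/n$ tend to zero along $\omega$. Since $n^3/c_n\to6$, Proposition~\ref{prop:lip} shows that the limit is unchanged. Invariance, the cocycle identity and the bound follow from Theorem~\ref{thm:BBI}.

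Let $E'$ be another sequence. Apply Lemma~\ref{lem:prism} to the maps $g\mapsto gE_n$ and $g\mapsto gE_n'$ on $\GL_n(\C)$. We get invariant cochains $h_n$ with $|h_n|\le3c_nv_3$. By Proposition~\ref{prop:lip} again, $\lim_\omega h_n/c_n$ is well defined on $\cP^3$. It is a bounded invariant primitive of $b_{E'}-b_E$.
\end{proof}

\begin{definition}
The class $\beta=[b_E]$ will be called the \emph{volume class} of $\cP$. If $N$ is a closed, oriented $3$-manifold and $\theta\colon\pi_1N\to\cP$ is a homomorphism, the \emph{volume of $\theta$} is $\langle\theta^*\beta,[N]\rangle$.
\end{definition}

\subsection{Sums of symmetric powers}

Let $\rho_1,\dots,\rho_j$ be homomorphisms from a group $\Gamma$ to $\SL_2(\C)$. Let $t_1,\dots,t_j$ be non-negative numbers whose sum is at most $1$, and put $n_l=\lfloor t_ln\rfloor$. The block diagonal representations
\[
\pi_{n_1}\rho_1\oplus\dots\oplus\pi_{n_j}\rho_j\oplus 1\colon\Gamma\to\GL_n(\C)
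\]
define a homomorphism to $\cG$, and hence to $\cP$. We denote it by $t_1\rho_1\oplus\dots\oplus t_j\rho_j$.

\begin{proposition}\label{prop:cubic}
In $\HH_b^3(\Gamma;\R)$ we have
\[
(t_1\rho_1\oplus\dots\oplus t_j\rho_j)^*\beta=\sum_{l=1}^jt_l^3\,\rho_l^*\vol .
\]
\end{proposition}
\begin{proof}
Choose $E_n$ so that the partial sums of the blocks are among its members, and so that it induces $\varphi_{n_l}(\xi)$ on the $l$-th block. By Lemma~\ref{lem:add}, the value of $B_n$ on four translates of $E_n$ is a sum over the blocks. The trivial block contributes zero, because $B_n$ is alternating. By Theorem~\ref{thm:BBI}, the $l$-th block contributes
\[
c_{n_l}\Vol\big(\rho_l(\gamma_0)\xi,\dots,\rho_l(\gamma_3)\xi\big).
\]
Finally, $c_{n_l}/c_n$ tends to $t_l^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Proposition~\ref{prop:cubic} with $j=1$, $t_1=1$ and $\rho_1$ the identity. Put $z=(\pi\rho)_*[M]$, in either of the two groups. By \eqref{eq:dual}, \eqref{eq:GT} and Lemma~\ref{lem:def},
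\[
\Vol(M)=\langle\beta,z\rangle\le\|\beta\|_\infty\|z\|_1\le v_3\,\|[M]\|_1=\Vol(M).
\]
Hence $\|\beta\|_\infty=v_3$ and $\|z\|_1=\|[M]\|_1$, which gives the other two assertions.
\end{proof}

We also obtain a sharp Milnor--Wood inequality for approximate representations.

\begin{corollary}
Let $N$ be a closed, oriented $3$-manifold with simplicial volume $\|N\|$. The volume of any homomorphism $\pi_1N\to\cP$ lies in $[-v_3\|N\|,v_3\|N\|]$. If $N$ is hyperbolic, every value in this interval occurs.
\end{corollary}
\begin{proof}
The bound follows from \eqref{eq:dual}. For $t\in[0,1]$, the homomorphisms $t\rho$ and $t\bar\rho$ have volumes $\pm t^3\Vol(N)$.
\end{proof}

\begin{rem}
The class $\beta$ vanishes on the image of $\prod_n\mathrm U(n)$, and so on all approximations by permutation matrices. Indeed, a bounded primitive is given there by
\[
\lim_\omega \frac1{c_n}\int B_n(F,g_{0,n}E_n,g_{1,n}E_n,g_{2,n}E_n)\,dF,
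\]
where $dF$ is the unitarily invariant probability measure on flags.
\end{rem}

\section{Higher degrees and $K$-theory}\label{sec:higher}

This section contains two further applications of Proposition~\ref{prop:cubic}, one in each subsection.

\begin{theorem}\label{thm:cup}
There are classes $\alpha_1,\alpha_2,\ldots\in\HH^3_b(\cG;\R)$ whose products
\[
\alpha_{i_1}\cup\dots\cup\alpha_{i_j},\qquad i_1<\dots<i_j,
\]
have linearly independent images in $\HH^*(\cG;\R)$. In particular, $\HH_b^{3j}(\cG;\R)$ and $\HH_{3j}(\cG;\R)$ are infinite-dimensional for all $j\ge1$.
\end{theorem}

\begin{theorem}\label{thm:K3}
There is a surjective homomorphism $K_3(\cM)\to\R$.
\end{theorem}

\subsection{Galois conjugates}

A field automorphism $\sigma$ of $\C$ acts on matrices entry by entry and preserves their rank. It therefore acts on $\cG$. The maps $\pi_n$ are given by polynomials with integer coefficients, so they commute with $\sigma$. Proposition~\ref{prop:cubic} then gives
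\begin{equation}\label{eq:galois}
(t_1\rho_1\oplus\dots\oplus t_j\rho_j)^*\sigma^*\beta=\sum_{l=1}^jt_l^3\,(\sigma\rho_l)^*\vol .
\end{equation}

We will evaluate these classes on arithmetic manifolds, for which we refer to \cite{MR}. Let $K\subset\C$ be a non-real number field with exactly one complex place. Choose a division quaternion algebra over $K$ ramified at all real places, and an order $\cO$ in it. A torsion-free subgroup of finite index in the norm one group of $\cO$ is a cocompact lattice in $\SL_2(\C)$, with traces in the ring of integers $\cO_K$. We call it a \emph{lattice over $K$}.

\begin{proof}[Proof of Theorem~\ref{thm:cup}]
Let $p_1,p_2,\dots$ be the prime numbers. Take a lattice $\Gamma_l$ over $\Q(\sqrt{-p_l})$, with inclusion $\rho_l\colon\Gamma_l\to\SL_2(\C)$ and quotient manifold $M_l$. Let $\mu_l\in\HH^3(\Gamma_l;\R)$ be the class with $\langle\mu_l,[M_l]\rangle=1$.

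The numbers $-p_l$ are independent modulo squares. So for each $i$ there is an automorphism $\sigma_i$ of $\C$ which changes the sign of $\sqrt{-p_i}$ and fixes $\sqrt{-p_l}$ for all $l\ne i$. Define
\[
\alpha_i=\frac{\beta-\sigma_i^*\beta}{2\Vol(M_i)} .
\]
An irreducible representation is determined up to conjugacy by its character. Hence $\sigma_i\rho_l$ is conjugate to $\rho_l$ if $l\ne i$, and to $\bar\rho_l$ if $l=i$.

Let $L$ be a set of $j$ indices. Put $\Gamma_L=\prod_{l\in L}\Gamma_l$ and $M_L=\prod_{l\in L}M_l$, and let $\mathrm{pr}_l$ be the projections. Consider
\[
\theta_L=\bigoplus_{l\in L}\tfrac1j(\rho_l\circ\mathrm{pr}_l)\colon\Gamma_L\to\cG .
\]
By \eqref{eq:galois} and \eqref{eq:GT}, the image of $\theta_L^*\alpha_i$ in ordinary cohomology is $j^{-3}\mathrm{pr}_i^*\mu_i$ if $i\in L$, and is zero otherwise. Therefore
\[
\big\langle\alpha_{i_1}\cup\dots\cup\alpha_{i_j},(\theta_L)_*[M_L]\big\rangle=
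\begin{cases}\pm j^{-3j}&\text{if }\{i_1,\dots,i_j\}=L,\\ 0&\text{otherwise.}\end{cases}
\]
This proves that the products are independent, and so are the classes $(\theta_L)_*[M_L]$.
\end{proof}

\subsection{A regulator}

For each $m$, the group $\GL_m(\cM)$ is the rank ultraproduct of the groups $\GL_{mn}(\C)$. Let $E_{mn}$ be the coordinate flag of $\C^{mn}$. The proof of Lemma~\ref{lem:def} shows that
\[
b^{(m)}(g_0,\dots,g_3)=\lim_\omega\frac1{c_n}B_{mn}(g_{0,n}E_{mn},\dots,g_{3,n}E_{mn})
\]
is a cocycle on $\GL_m(\cM)$. By Lemma~\ref{lem:add}, $b^{(m+1)}$ restricts to $b^{(m)}$ under $g\mapsto g\oplus1$. These cocycles thus define a cocycle on the stable group $\GL_\infty(\cM)$. Composing evaluation on it with the Hurewicz map, we get a homomorphism
\[
\operatorname{reg}\colon K_3(\cM)\to\HH_3(\GL_\infty(\cM);\Z)\to\R .
\]

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Let $M$ be a hyperbolic integral homology sphere, for instance the $1/q$-surgery on the figure eight knot with $q$ large \cite{Thurston}. Its plus construction $M^+$ is a simply connected homology $3$-sphere, so it is homotopy equivalent to $S^3$. For $t\in[0,1]$, the homomorphism $t\rho$ induces a map
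\[
S^3\simeq M^+\to B\GL_\infty(\cM)^+ .
\]
This is an element of $K_3(\cM)$ with Hurewicz image $(t\rho)_*[M]$. By Proposition~\ref{prop:cubic}, its regulator is $t^3\Vol(M)$. So the image of $\operatorname{reg}$ is a subgroup of $\R$ which contains an interval.
\end{proof}

\section{Finite simple groups}\label{sec:finite}

Given finite fields $\F_{q_n}$, let $\cS$ be the quotient of $\prod_n\SL_n(\F_{q_n})$ by the sequences whose projective rank is $o(n)$ along $\omega$. This is the metric ultraproduct of the groups $\PSL_n(\F_{q_n})$.

\begin{theorem}\label{thm:finite}
There is a sequence of integers $P(n)$ with the following property. If $\F_{q_n}$ has characteristic greater than $P(n)$ for all $n$, then there are a closed hyperbolic $3$-manifold $M$ and a homomorphism $\theta\colon\pi_1M\to\cS$ such that
\[
\|\theta_*[M]\|_1=\Vol(M)/v_3 .
\]
In particular, $\HH_3(\cS;\R)\ne0$ and $\HH^3_b(\cS;\R)\ne0$.
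\end{theorem}

We cannot take a limit of cocycles on the finite groups, since averaging would make it a coboundary. Instead we will map the finitely generated subgroups of $\cS$ to $\cP$.

\subsection{Lifting to characteristic zero}

The following form of the Lefschetz principle is well known.

\begin{lemma}\label{lem:lift}
Let $K\subset\C$ be a number field, and $\mathcal F$ a finite set of polynomials in $s$ variables over $\cO_K$. There is an integer $P$ such that, for every field $\F$ of characteristic greater than $P$, every ring homomorphism $\cO_K\to\F$ and every $a\in\F^s$, some $a'\in\C^s$ satisfies
\[
f(a)=0\iff f(a')=0,\qquad\text{for all }f\in\mathcal F .
\]
\end{lemma}
\begin{proof}
Suppose that $\mathcal F_0\subset\mathcal F$ is not the set of members of $\mathcal F$ vanishing at any complex point. Let $g$ be the product of the other members. Then $g$ vanishes on the common zeros of $\mathcal F_0$. By the Nullstellensatz, after clearing denominators, there is an identity
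\[
D\,g^e=\sum_{f\in\mathcal F_0}h_ff
\]
over $\cO_K$, where $D$ and $e$ are positive integers. So $\mathcal F_0$ does not occur in characteristic greater than $D$ either. There are only finitely many subsets $\mathcal F_0$.
\end{proof}

\subsection{Proof of the theorem}

Let $K$ be either $\Q(\sqrt{-3})$ or a non-real conjugate of $\Q(\sqrt[3]{2})$. For every prime $p>3$, one of these two fields admits a homomorphism $\cO_K\to\F_p$. The first does if $p\equiv1 \pmod 3$, and the second does if $p\equiv2\pmod 3$.

For each of the two fields, fix a lattice $\Gamma$ over $K$, with inclusion $\rho$ and quotient manifold $M$. For all but finitely many primes $\mathfrak p$ of $K$ we have $\cO/\mathfrak p\cO\cong\Mat_2(\cO_K/\mathfrak p)$. Hence, for large $p$, a homomorphism $\cO_K\to\F_p$ yields a representation $\Gamma\to\SL_2(\F_p)$ whose character is the reduction of the character of $\rho$.

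Fix a finite presentation of $\Gamma$, with generators $a_1,\dots,a_s$. Fix also a finite set $U\subset\Gamma$ whose traces determine the character of any representation in $\SL_2(\C)$, see \cite{CS}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We first define $P(n)$. Take as variables the entries of $2\times2$ matrices $X_1,\dots,X_s$, the entries of $n\times n$ matrices $Y_1,\dots,Y_n$, and one scalar $z_w$ for each group word $w$ of length at most $n$ in $s+n$ letters. Inverse matrices are to be read as adjugates. Let $\mathcal F_n$ consist of the following polynomials:
\begin{enumerate}
\item $\det X_i-1$, $\det Y_i-1$ and the variables $z_w$;
\item the entries of $r(X)-1$ for the relators $r$ of $\Gamma$, and $\tr u(X)-\tr\rho(u)$ for $u\in U$;
\item all minors of the matrices $w(\pi_n(X),Y)-z_w$.
\end{enumerate}
Choose $P(n)>3$ larger than the exceptional primes above and than the bound of Lemma~\ref{lem:lift} for $\mathcal F_n$, for both fields $K$.

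Assume now that $\F_{q_n}$ has characteristic greater than $P(n)$. For one of the two fields there are homomorphisms $\cO_K\to\F_{q_n}$ for $\omega$-almost all $n$. We consider only these $n$. Let $\rho_n\colon\Gamma\to\SL_2(\F_{q_n})$ be the resulting representations, and let $\theta\colon\Gamma\to\cS$ be given by the sequence $(\pi_n\rho_n)$.

Let $H\subset\cS$ be generated by $\theta(\Gamma)$ and finitely many elements $h_1,\dots,h_m$, with representatives $(h_{i,n})$. We claim that there is a homomorphism $\psi\colon H\to\cP$ such that $\psi\theta=\pi\rho$.

For $n\ge m$, give the variables the following values in $\F_{q_n}$. Put $X_i=\rho_n(a_i)$. Put $Y_i=h_{i,n}$ for $i\le m$, and $Y_i=1$ for $i>m$. Let $z_w$ be a non-zero scalar which realizes the projective rank of $w(\pi_n(X),Y)$. Lemma~\ref{lem:lift} provides complex values $X',Y',z'$ at which exactly the same members of $\mathcal F_n$ vanish.

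By the first two items, the matrices $X_i'$ define a representation of $\Gamma$ with the character of $\rho$. We conjugate the $X_i'$ by a suitable $g\in\SL_2(\C)$, and the $Y_i'$ by $\pi_n(g)$, so that $X_i'=\rho(a_i)$. By the third item, for every word $w$ of length at most $n$,
\[
\rank\big(w(\pi_n(X'),Y')-z'_w\big)=\rank\big(w(\pi_n(X),Y)-z_w\big).
\]
Hence every relation among the generators $\theta(a_i)$ and $h_i$ of $H$ is satisfied in $\cP$ by the elements $\pi\rho(a_i)$ and the classes of the sequences $Y_i'$. This defines $\psi$ and proves the claim.

Finally, let $z$ be a real cycle on $\cS$ representing $\theta_*[M]$. Chains are finite, so $z$ already represents $\theta_*[M]$ in some subgroup $H$ as above. Then $\psi_*z$ represents $(\pi\rho)_*[M]$. By Theorem~\ref{thm:main}, the $\ell^1$-norm of $z$ is at least $\Vol(M)/v_3$. The opposite inequality for the seminorm follows from \eqref{eq:GT}.
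\end{proof}

\section{Dimension expansion}\label{sec:exp}

Proposition~\ref{prop:cubic} shows that splitting $\C^n$ into blocks loses volume, whereas the symmetric powers have the largest possible volume. This suggests that they have no almost invariant subspaces. The precise statement is as follows; it contains the last theorem of the introduction.

\begin{theorem}\label{thm:exp}
Let $\Gamma\subset\SL_2(\C)$ be a cocompact lattice with a finite generating set $S$. There is $C>0$ such that, for all $n$ and all subspaces $W\subset\C^n$ of dimension $m$,
\[
\max_{s\in S}d\big(W,\pi_n(s)W\big)\ge\frac{m(n-m)}{Cn}.
\]
\end{theorem}

\subsection{Flags adapted to a subspace}

For a flag $F$ and a subspace $W$, the spaces $F^j\cap W$ and $F^j+W$, with repetitions removed, form a flag $F^W$. It has $W$ as a member.

\begin{lemma}\label{lem:adapt}
If $\dim W=\dim W'$, then $d(F^W,F^{W'})\le d(W,W')$.
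\end{lemma}
\begin{proof}
Consider members of the two flags of the same dimension $k$. If $k\le\dim W$, they are $F^a\cap W$ and $F^{a'}\cap W'$, and by symmetry we may assume that $a\le a'$. Their intersection contains $F^a\cap W\cap W'$, which has dimension at least $k-d(W,W')$. If $k\ge\dim W$, they are $F^a+W$ and $F^{a'}+W'$, and again we may assume that $a\le a'$. Their sum is $F^{a'}+W'+W$, which has dimension at most $k+d(W,W')$.
\end{proof}

Apply Lemma~\ref{lem:prism} on $\mathbf P^1(\C)$ to the maps $p(\xi)=\varphi_n(\xi)^W$ and $q(\xi)=\varphi_n(\xi)$. Let $h_W$ be the alternation of the resulting cochain.

\begin{lemma}\label{lem:hW}
The function $h_W$ is bounded, Borel measurable and alternating. For $g\in\SL_2(\C)$ and subspaces $W,W'$ of dimension $m$, the following assertions hold:
\begin{enumerate}
\item $h_{\pi_n(g)W}(g\xi_0,g\xi_1,g\xi_2)=h_W(\xi_0,\xi_1,\xi_2)$.
\item $|h_W-h_{W'}|\le36v_3n^2\,d(W,W')$.
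\item If $\Vol(\xi_0,\dots,\xi_3)=v_3$, then $\delta h_W(\xi_0,\dots,\xi_3)\ge \frac12 v_3\,nm(n-m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $F\mapsto F^W$ is continuous on each of the finitely many Borel sets where the numbers $\dim(F^j\cap W)$ are constant. This gives measurability, and the first assertion follows from the invariance of $B_n$.

The three terms in Lemma~\ref{lem:prism} contain one, two and three flags depending on $W$. So the second assertion follows from Proposition~\ref{prop:lip} and Lemma~\ref{lem:adapt}.

Alternation commutes with $\delta$, and hence $\delta h_W=q^*B_n-p^*B_n$. On the given quadruple, $q^*B_n$ equals $c_nv_3$. By Lemma~\ref{lem:add} and Theorem~\ref{thm:BBI}, $p^*B_n$ is at most $(c_m+c_{n-m})v_3$. The third assertion follows, because
\[
c_n-c_m-c_{n-m}=\tfrac12\,nm(n-m).\qedhere
\]
\end{proof}

\subsection{Averaging over regular tetrahedra}

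The last step is the smearing argument of Gromov and Thurston \cite{Thurston}. We average over all regular tetrahedra, so that the contributions of the faces almost cancel.

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Put $G=\SL_2(\C)$ and $r=\max_{s\in S}d(W,\pi_n(s)W)$. Fix a quadruple $(\xi_0,\dots,\xi_3)$ of volume $v_3$, and let $\tau_i$ be the triple obtained by omitting $\xi_i$. Choose $u_i\in G$ which exchanges two points of $\tau_i$ and fixes the third.

Let $D\subset G$ be a relatively compact Borel fundamental domain for the left action of $\Gamma$. Only finitely many $\gamma\in\Gamma$ satisfy $Du_i\cap\gamma D\ne\emptyset$ for some $i$. Let $L\ge1$ be a bound for their word lengths with respect to $S$. It depends neither on $n$ nor on $W$.

For $g\in\gamma D$, put $W_g=\pi_n(\gamma)W$. The triangle inequality gives $d(W_g,W_{gu_i})\le Lr$. Consider the functions
\[
f_i(g)=h_{W_g}(g\tau_i),\qquad i=0,\dots,3.
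\]
By the first assertion of Lemma~\ref{lem:hW}, they are defined on $\Gamma\backslash G$. Since $u_i$ acts on $\tau_i$ by a transposition, $f_i(gu_i)=-h_{W_{gu_i}}(g\tau_i)$. The second assertion then yields
\[
|f_i(g)+f_i(gu_i)|\le36v_3n^2Lr .
\]
Integrating against the $G$-invariant probability measure on $\Gamma\backslash G$, we get
\[
\Big|\int f_i\Big|\le18v_3n^2Lr .
\]
On the other hand, the third assertion gives, for every $g$,
\[
\sum_{i=0}^3(-1)^if_i(g)\ge\tfrac12v_3\,nm(n-m).
\]
Therefore $\frac12nm(n-m)\le72n^2Lr$, and the theorem holds with $C=144L$.
\end{proof}

\end{document}
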